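# Positive Lyapunov exponents for singular holomorphic foliations by curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The holonomy of a generic holomorphic foliation of $\mathbb P^2$ contracts exponentially. We show that this fails for most foliations in high dimension. If $n$ and $d$ exceed absolute constants, there is an open set of foliations by curves of degree $d$ on $\mathbb P^n$, of relative volume at least $1-d^{-n}$, for which the positive Lyapunov exponents add up to at least a constant times $n$ on every leaf. We also prove a universal upper bound: for a generic foliation of any degree $d\ge2$ on any $\mathbb P^n$, the largest mean exponent of almost every leaf is at most $1/2$.

## 1. Introduction

This article has two goals. The main one is to determine the sign of the largest Lyapunov exponent of a typical foliation by curves in high dimension. The other is to bound that exponent independently of the dimension and the degree.

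Let $\mathscr F$ be a foliation by curves of degree $d\ge 2$ on $\mathbb P^n$, $n\ge2$, whose singular set $E$ consists of nondegenerate points. For $p\notin E$, let $\phi_p:\mathbb D\to L_p$ be a universal covering of the leaf through $p$, with $\phi_p(0)=p$. Let $\mathcal H_p(\zeta)$ be the linear holonomy along $\phi_p([0,\zeta])$, and let $\sigma_1(\zeta)\ge\dots\ge\sigma_{n-1}(\zeta)$ be its singular values for the Fubini–Study metric.

We give $\mathbb D$ the Poincaré metric of curvature $-1$, and we normalize its Brownian motion to escape at speed $1$. The *mean Lyapunov exponents* at hyperbolic distance $R$ are
$$
\lambda_j(p,R):=\frac1R\int_0^{2\pi}\log\sigma_j(re^{i\vartheta})\,\frac{d\vartheta}{2\pi},\qquad r=\tanh (R/2).
$$
The space $\mathscr F_d(\mathbb P^n)$ of foliations of degree $d$ carries a Fubini–Study volume of total mass $1$, see Subsection 2.4.

**Theorem 1.1 (Main Theorem).** *There are absolute constants $c>0$, $n_0$ and $d_0$ with the following property. Let $n\ge n_0$, $d\ge d_0$ and $k:=\lfloor n/2\rfloor$. There is an open set $\mathcal O\subset\mathscr F_d(\mathbb P^n)$ of volume at least $1-d^{-n}$, consisting of foliations with nondegenerate singularities, such that for every $\mathscr F\in\mathcal O$ and **every** $p\notin E$:*

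1. $\displaystyle\liminf_{R\to\infty}\big(\lambda_1(p,R)+\dots+\lambda_k(p,R)\big)\ge cn$;
2. *for almost every Brownian path $(\zeta_\tau)$ issued from $0$,*
$$\limsup_{\tau\to\infty}\frac1\tau\log\big\|{\textstyle\bigwedge^k}\mathcal H_p(\zeta_\tau)\big\|\ge cn .$$

Call $\mathscr F$ *generic* if its singularities are hyperbolic and linearizable and it has no invariant algebraic curve. By [LS] and Siegel's linearization theorem, almost every foliation of degree $d\geq 2$ is generic. The next result has no restriction on the dimension.

**Theorem 1.2.** *Let $\mathscr F$ be a foliation of degree $d\ge2$ on $\mathbb P^n$ with nondegenerate singularities. For Lebesgue almost every $p$ and every $\epsilon>0$, the set $\{R:\lambda_1(p,R)\ge\frac12+\epsilon\}$ has finite length. If $\mathscr F$ is generic, then for almost every $p$,*
$$\limsup_{R\to\infty}\lambda_1(p,R)\le\tfrac12 .$$

**Corollary 1.3.** *Let $\mathscr F\in\mathcal O$.*

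1. *If the Lyapunov exponents of a directed positive harmonic current exist in the sense of Oseledec, then the positive ones add up to at least $cn$.*
2. *If $\mathscr F$ is generic, then for almost every $p$ and every $j\le cn$,*
$$c\le\liminf_{R\to\infty}\lambda_j(p,R)\le\limsup_{R\to\infty}\lambda_j(p,R)\le\tfrac12 .$$

In codimension one the picture is the opposite. Deroin and Kleptsyn [DK] proved that a compact transversely conformal lamination without invariant transverse measure has negative exponents. A generic foliation of $\mathbb P^2$ directs a unique harmonic current of mass one (see [DNS]), and Nguyên [N1, N2] showed that its exponent exists and equals $-\frac{d+2}{d-1}$. Transverse contraction is also behind the structural stability of the Jouanolou foliations [AD, Ge].

The survey [N4] asks for a theory of Lyapunov exponents in higher dimension. The vanishing of Lelong numbers proved in [N3] is a step towards it. As we check in Proposition 2.2, it implies that the *sum* of the mean exponents of a generic foliation tends to $-\frac{d+n}{d-1}$. Theorem 1.1 shows that this negative sum typically conceals a large amount of expansion. In particular, arguments based on contraction of the holonomy, such as those of [DK], cannot apply to most foliations in high dimension. To our knowledge, no open set of foliations of $\mathbb P^n$ with a positive exponent was known.

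The main idea is as follows. The mean growth of a $k$-plane transported along a leaf is an integral of its squared second fundamental form, as in the Kontsevich–Forni formula [Fo]. A Bochner inequality bounds this integral from below wherever the first and second derivatives of the vector field have no common almost invariant subspace of middle dimension. This is an expansion property of the kind known for quantum expanders [Ha]. For a Gaussian vector field it holds outside a set which is too sparse to carry more than half of the area of any leaf. Theorem 1.2 comes from the plurisubharmonic variation of Bergman kernels [Be, GZ], applied to the universal coverings of the leaves as in the work of Ilyashenko and Brunella [Il, Br].

Section 2 contains the background. The Bochner inequality is proved in Section 3 and the probabilistic estimates in Section 4. Section 5 proves the Main Theorem. Section 6 proves Theorem 1.2 and Corollary 1.3, and ends with some remarks.

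**Notation.** We put $N:=n+1$. For an operator, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert–Schmidt norm. We write $m_r(u)$ for the mean of $u$ on $\{|\zeta|=r\}$, and $dA$ for the area element. On $\mathbb P^n$ we use
$$\omega:=i\partial\bar\partial\log\|x\|^2,\qquad \omega_d:=d\cdot\omega,\qquad \operatorname{dist}_d:=\sqrt d\,\operatorname{dist},$$
where $\cos\operatorname{dist}([x],[y])=|\langle x,y\rangle|$ for unit vectors. In Section 4 the letter $C$ denotes absolute constants. In Sections 2 and 6, constants may depend on the foliation.

## 2. Background

### 2.1. Homogeneous vector fields and holonomy

A foliation of degree $d$ is induced by a homogeneous polynomial map $V:\mathbb C^N\to\mathbb C^N$ of degree $d$. Put
$$
\varphi(x):=\log\|x\|^2,\qquad s(x):=\frac{\|x\wedge V(x)\|}{\|x\|^{d+1}},\qquad A(x):=DV(x).
$$
The function $s$ is bounded on $\mathbb P^n$ and vanishes exactly on $E$. Along a solution of $dx/dt=V(x)$ we write $\Box:=\partial_t\partial_{\bar t}$. Then
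$$
\Box\varphi=s^2\|x\|^{2d-2}.\tag{2.1}
$$

Given a lift $x(0)$ of $p$, the covering $\phi_p$ has a lift $x(\zeta)$ with $x'=t'V(x)$, where $t(\zeta)$ is holomorphic, $t(0)=0$ and $t'$ does not vanish. Indeed, any lift satisfies $\tilde x'=a\tilde x+bV(\tilde x)$ with $b$ nowhere zero, and we take $x=e^{-\int a}\tilde x$.

The normal space at $[x]$ is $\mathbb C^N/\operatorname{span}(x,V(x))$, and the holonomy is induced by the equation $dv/dt=A(x)v$. Note that $V(x)$ and $x+(d-1)tV(x)$ are solutions of this equation. If $v_1,\dots,v_j$ are further solutions, the Fubini–Study volume spanned by their normal classes is
$$
\operatorname{vol}(v_1,\dots,v_j)=\frac{\|x\wedge V\wedge v_1\wedge\dots\wedge v_j\|}{s\,\|x\|^{d+1+j}} .\tag{2.2}
$$

### 2.2. The Poincaré metric

Each leaf carries the metric $g:=\|x\|^{2d-2}|dt|^2$. It is complete, because the flow issued from a unit vector is defined and close to its starting point on a disc $\{|t|<c_V\}$ of fixed radius. It has negative curvature by (2.1). We compare it with the Poincaré metric through
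$$\eta:=\|x\|^{d-1}|t'(\zeta)|\,(1-|\zeta|^2).$$
The following lemma goes back to Glutsyuk and Lins Neto [Gl, LN].

**Lemma 2.1.** *If $d\ge2$ and the singularities are nondegenerate, then the leaves are hyperbolic and*
$$c_V\le\eta\le C(1+|\log s|).$$
*Moreover, $m_r(\varphi)\le CR+\varphi(x(0))$.*

*Proof.* Put $L:=\Lambda-\log s^2$, with a constant $\Lambda$ so large that $L\ge12$. Put also $\kappa:=\Box\log\|x\wedge V\|^2\ge0$. At a point where $\|x\|=1$,
$$
\Box\log\big(\|x\|^{2d-2}L^{-2}\big)=\Big(d-1-\frac{2d+2}{L}\Big)s^2+\frac{2\kappa}L+\frac{2|\partial_t\log s^2|^2}{L^2}.
$$
The first term is at least $s^2/2$. Near a singular point, $\kappa+|\partial_t\log s^2|^2\ge s^{-2}\Box s^2$. This is bounded below by a positive constant, since the linear part of the foliation is invertible.

So $gL^{-2}$ has curvature bounded above by a negative constant. The Ahlfors–Schwarz lemma gives hyperbolicity and the upper bound for $\eta$. The lower bound is the Schwarz lemma for the flow discs of radius $c_V$. Finally, $s\eta$ is bounded, and $\varphi_{\zeta\bar\zeta}=s^2\eta^2(1-|\zeta|^2)^{-2}$. This gives the last assertion. ∎

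### 2.3. Lelong numbers and the sum of the exponents

We use the following theorem of Nguyên [N3, Corollary 1.4]: *a positive harmonic current directed by a generic foliation of $\mathbb P^n$ has zero Lelong number at every point.*

**Proposition 2.2.** *If $\mathscr F$ is generic and $p\notin E$, then as $R\to\infty$,*
$$
m_r(\log s)=o(R),\qquad m_r(\log\|x\|)=\frac R{d-1}+o(R),\qquad\sum_{j=1}^{n-1}\lambda_j(p,R)\to-\frac{d+n}{d-1}.
$$

*Proof.* Since $\log|t'|$ is harmonic,
$$(d-1)\,m_r(\log\|x\|)=R+m_r(\log\eta)+O(1).\tag{2.3}$$
By Lemma 2.1, the mass of the current $(\phi_p)_*\log^+(r/|\zeta|)$ is therefore comparable to $R$. Let $T_r$ be this current normalized to have mass one. Every limit $T$ of $T_r$ as $r\to1$ is a directed positive harmonic current [FS].

In coordinates $z$ centered at $a\in E$, cut off the function $\log(|z|/h)$ between the radii $h/2$ and $h$. We get a function $\ell_a\le0$, supported in $\{|z|\le h\}$, with $i\partial\bar\partial\ell_a\ge-Ch^{-2}\omega$. The difference $\log s-\sum_a\ell_a$ is bounded. Along a sequence for which $T_r\to T$, Jensen's formula thus gives
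$$\limsup R^{-1}m_r(-\log s)\le Ch^{-2}\sum_{a\in E}\|T\|_{\{|z|\le h\}} .$$
The right side tends to $0$ with $h$, because the Lelong numbers vanish. This proves the first assertion.

The second assertion follows from (2.3) and Lemma 2.1. The third follows from (2.2) with $j=n-1$, where the numerator is the modulus of a holomorphic function without zeros. ∎

### 2.4. Gaussian vector fields

We give the space of homogeneous maps $V$ of degree $d$ the Hermitian norm whose reproducing kernel is $\langle x,y\rangle^d\,\mathrm{Id}$. We also give it the centered complex Gaussian law of covariance $N^{-1}\langle x,y\rangle^d\,\mathrm{Id}$. The space $\mathscr F_d(\mathbb P^n)$ is Zariski open in the projectivized quotient of this space by the radial fields. The image of the Gaussian law is the Fubini–Study volume of the quotient norm.

We use the Gaussian concentration inequality: if $F$ is an $L$-Lipschitz function of $V$, then
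$$
\mathbf P\big(F\ge\mathbf EF+u\big)\le e^{-Nu^2/L^2}\qquad(u>0).\tag{2.4}
$$

## 3. Geometry of parallel planes along a leaf

Let $k=\lfloor n/2\rfloor$. For a unit vector $x$, let $\Pi$ be the orthogonal projection onto $x^\perp$. For a unit vector $y\in x^\perp$, define two endomorphisms of $x^\perp$ by
$$
G_x:=d^{-1/2}\,\Pi\,DV(x),\qquad G_{x,y}:=d^{-1}\,\Pi\,D^2V(x)(y,\cdot).
$$
Put
$$
\alpha(x):=\|V(x)\|+\|G_x\|,\qquad
\beta(x):=\inf_{y,Q}\ N^{-1/2}\Big(\|Q^\perp G_xQ\|_2^2+\|Q^\perp G_{x,y}Q\|_2^2\Big)^{1/2}.
$$
Here $Q$ runs over the orthogonal projections of $x^\perp$ of rank $k+1$, and $Q^\perp=\mathrm{Id}-Q$. Both functions depend only on $[x]$.

**Definition 3.1.** Given $K\ge1$ and $\delta>0$, a point of $\mathbb P^n$ is *good* if $\alpha\le K$ and $\beta\ge\delta$ at this point.

Fix a leaf, and solutions $v_1,\dots,v_k$ of $dv/dt=Av$ whose normal classes are independent. Let $Y(t)$ be the matrix with columns $V(x)$, $x+(d-1)tV(x)$, $v_1,\dots,v_k$. Let $P$ be the orthogonal projection onto its range, and put
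$$
B:=P^\perp AP,\qquad S:=\log\det Y^*Y=\log\|x\wedge V\wedge v_1\wedge\dots\wedge v_k\|^2 .
$$

**Lemma 3.2.** *We have $\Box S=\|B\|_2^2$ and*
$$\partial_tB=P^\perp(\partial_tA)P+P^\perp AB-BAP.$$
*For every smooth real function $\psi$,*
$$
\Box\big(e^{-\psi}\|B\|_2^2\big)=e^{-\psi}\Big(\|\partial_tB-\psi_tB\|_2^2-2\|B^*B\|_2^2-\|B\|_2^2\,\Box\psi\Big).\tag{3.1}
$$

*Proof.* From $P=Y(Y^*Y)^{-1}Y^*$ and $\partial_tY=AY$ we get $\partial_tP=B$, $\partial_{\bar t}P=B^*$ and $\partial_tS=\operatorname{tr}(PA)$. Since $A$ is holomorphic, $\Box S=\operatorname{tr}(B^*A)=\|B\|_2^2$.

Differentiating $B=P^\perp AP$ gives the formula for $\partial_tB$, together with
$$\partial_{\bar t}B=\partial_tB^*=BB^*-B^*B.$$
This last operator is block diagonal with respect to $P$, so $\partial_t\|B\|_2^2=\operatorname{tr}(B^*\partial_tB)$. We differentiate once more and use $B^2=0$:
$$
\Box\|B\|_2^2=\|\partial_tB\|_2^2+\operatorname{tr}\big(B^*\partial_t(BB^*-B^*B)\big)=\|\partial_tB\|_2^2-2\|B^*B\|_2^2 .
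$$
Formula (3.1) now follows from the Leibniz rule. ∎

**Proposition 3.3.** *Let $\chi:\mathbb P^n\to[0,1]$ be a smooth function which is positive only at good points and satisfies*
$$
i\partial\chi\wedge\bar\partial\chi\le K\omega_d,\qquad i\partial\bar\partial\chi\ge-K\omega_d .\tag{3.2}
$$
*Put $f:=\chi^2\|B\|_2^2\,\|x\|^{2-2d}$. Then $f$ is bounded, and there is a constant $C_1$, depending only on $K$, such that*
$$
\Box\Big(S+\frac f{C_1d}\Big)\ge\frac{\delta^2}{2C_1}\,Nd\,\chi^2\,\Box\varphi .
$$

*Proof.* By homogeneity we may work at a point where $\|x\|=1$. The range of $P$ contains $x$ and $V(x)$, and $Ax=dV(x)$, so $Bx=0$. Let $Q$ be the projection onto $\operatorname{range}(P)\cap x^\perp$. It has rank $k+1$, and
$$B=\sqrt d\,Q^\perp G_xQ.$$
In particular $f\le K^2Nd$. Where $\chi=0$, the function $f$ has a minimum and the inequality is clear. So we assume that $[x]$ is good.

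Write $V(x)=\varphi_t\,x+sy$, with $y\perp x$ a unit vector. Euler's identity gives
$$\partial_tA=(d-1)\varphi_tA+s\,D^2V(x)(y,\cdot).$$
We apply (3.1) with $\psi=(d-1)\varphi-2\log\chi$. On the range of $Q$,
$$
\chi\,(\partial_tB-\psi_tB)=\chi sd\,Q^\perp G_{x,y}Q+Z,
$$
where
$$Z:=\chi\sqrt d\,\big(Q^\perp G_xB-BG_xQ\big)+2\chi_tB .$$
Since $s\le K$ and $\|G_x\|\le K$, (3.2) shows that each of the three quantities
$$\|Z\|_2^2,\qquad\|B^*B\|_2^2,\qquad\chi^2\|B\|_2^2\,\Box\psi$$
is at most a constant depending on $K$ times $d\|B\|_2^2$.

On the other hand, $\beta(x)\ge\delta$ gives $\|Q^\perp G_{x,y}Q\|_2^2\ge\delta^2N-\|B\|_2^2/d$. Using $|a+b|^2\ge\frac12|a|^2-|b|^2$, we obtain
$$
\Box f\ge\tfrac12\delta^2Nd^2\chi^2s^2-C_1d\,\|B\|_2^2 .
$$
We conclude with $\Box S=\|B\|_2^2$ and (2.1). ∎

## 4. Gaussian vector fields: main estimates

In this section $V$ is Gaussian, and $n$ and $d$ are larger than suitable absolute constants. Balls are closed and are taken for $\operatorname{dist}_d$.

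A ball of $\operatorname{dist}$-radius $\theta\le\pi/2$ has relative volume $\sin^{2n}\theta$. Hence a ball of radius $a$ contains at most $(1+2a/\epsilon)^{2n}$ points with mutual distances at least $\epsilon$.

### 4.1. One ball

For $p\in\mathbb P^n$ put
$$
\Theta(p):=\sup_{\operatorname{dist}_d([x],p)\le1}\Big(\alpha(x)+\sqrt N\,\big(2\delta-\beta(x)\big)^+\Big).
$$

**Lemma 4.1.** *There is an absolute constant $\delta>0$ for which $\mathbf E\,\Theta(p)\le C$.*

*Proof.* We proceed in three steps.

**Step 1: size of $V$.** Represent $p$ by a unit vector. Let $M$ be the supremum of $\|V\|$ on the unit vectors lying over the ball of radius $5$ about $p$. Then $M$ is at most the supremum of the Gaussian process
$$\operatorname{Re}\big\langle V(p+w/\sqrt d),e\big\rangle,\qquad w\perp p,\quad\|w\|\le6,\quad\|e\|\le1 .$$
Each component of $\sqrt N\,V(p+w/\sqrt d)$ is a holomorphic function of $w$ with values in $L^2(\mathbf P)$, of norm at most $e^{\|w\|^2/2}$. So the increments of the process have standard deviation at most $CN^{-1/2}(\|w-w'\|+\|e-e'\|)$.

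The Sudakov–Fernique comparison with a linear process gives $\mathbf EM\le C$. By (2.4), $\mathbf P(M>C_0)\le e^{-N}$ for an absolute constant $C_0$.

**Step 2: regularity.** Let $x$ be a unit vector over the ball of radius $2$. The Cauchy inequalities for $w\mapsto V(x+w/\sqrt d)$ on $\{w\perp x,\ \|w\|\le3\}$ give
$$
\|D^jV(x)(y_1,\dots,y_j)\|\le CMd^{j/2}\qquad(j\le3)\tag{4.1}
$$
for unit vectors $y_i\perp x$. In particular $\alpha\le CM$ and $\|G_{x,y}\|\le CM$.

Now move $x$ along a geodesic by a one-parameter group of plane rotations, and transport $x^\perp$ by the same rotations. By (4.1) and the identities $DV(x)x=dV(x)$ and $D^2V(x)(x,\cdot)=(d-1)DV(x)$, the derivatives of $G_x$ and $G_{x,y}$ with respect to the angle have operator norm at most $CM\sqrt d$. Since $\|\cdot\|_2\le\sqrt N\|\cdot\|$, the function $\beta$ is $CM$-Lipschitz for $\operatorname{dist}_d$ on the ball of radius $1$. The expression defining $\beta$ is also $CM$-Lipschitz in $y$, and in $Q$ for the operator norm.

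**Step 3: a net.** Put $q:=(k+1)(n-k-1)$, so that $q\ge N^2/5$. Fix $x$, $y$ and $Q$. The operators $G_x$ and $G_{x,y}$ are independent, because they depend on Taylor coefficients of different orders. In an orthonormal basis containing $y$, their entries are independent with variances at least $1/(2N)$.

So the pair $(Q^\perp G_xQ,\,Q^\perp G_{x,y}Q)$ has a density on $\mathbb C^{2q}$ bounded by $(2N/\pi)^{2q}$. The probability that its norm is at most $3\delta\sqrt N$ is at most
$$\frac{(18\delta^2N^2)^{2q}}{(2q)!}\le(C\delta)^{4q}.$$

Every projection of rank $k+1$ has the form $e^{Z-Z^*}Q_0e^{Z^*-Z}$, where $Q_0$ is fixed, $Z=Q_0^\perp ZQ_0$ and $\|Z\|\le\pi/2$. By a volume comparison, these projections admit an $\epsilon$-net of cardinality at most $(C/\epsilon)^{2q}$ for the operator norm (compare [Sz]). The pairs $(x,y)$ require at most $(C/\epsilon)^{4n}$ points.

Take for $\epsilon$ a small absolute multiple of $\delta$. Suppose that $M\le C_0$ and that $\beta<2\delta$ somewhere in the ball of radius $1$. By Step 2, the event considered above then occurs for some triple in the nets. This has probability at most $(C\delta)^{2q}(C/\delta)^{4n}$. It is less than $e^{-N}$ if $\delta$ is a small absolute constant and $n$ is large. Therefore $\mathbf E\Theta(p)\le C\,\mathbf EM+4\delta\sqrt Ne^{-N}\le C$. ∎

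From now on $\delta$ is fixed.

### 4.2. Several balls

**Lemma 4.2.** *Let $p_1,\dots,p_m\in\mathbb P^n$ satisfy $\sum_j\exp(-\operatorname{dist}_d(p_i,p_j)^2/8)\le2$ for every $i$. If $K$ exceeds an absolute constant, then*
$$\mathbf P\big(\Theta(p_i)\ge K\ \text{for all }i\big)\le\exp(-K^2Nm/C).$$

*Proof.* Choose unit vectors $x_i$ over the balls of radius $1$ about $p_i$, and unit vectors $y_i\perp x_i$. For a scalar homogeneous polynomial $W$ of degree $d$, put
$$J_iW:=\Big(W(x_i),\ d^{-1/2}DW(x_i)|_{x_i^\perp},\ d^{-1}D^2W(x_i)(y_i,\cdot)|_{x_i^\perp}\Big).$$
By Cauchy's formula, the scalar product of $J_iW$ with a unit vector is the integral of $W$ against a measure of mass at most $3$ on the set
$$X_i:=\{x_i+w/\sqrt d:\ w\perp x_i,\ \|w\|\le2\}.$$
Since $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$, it follows that
$$
\|J_iJ_j^*\|\le9\sup_{z\in X_i,\,z'\in X_j}|\langle z,z'\rangle|^d\le C\exp\big(-\operatorname{dist}_d(p_i,p_j)^2/8\big).
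$$
Schur's test gives $\sum_i\|J_iW\|^2\le C\|W\|^2$.

We apply this to each component of a perturbation $W$ of $V$. Passing from $V$ to $V+W$ changes $\Theta(p_i)$ by at most $C\sup_{x_i,y_i}\|J_iW\|$. Hence $\sum_i\Theta(p_i)$ is a $C\sqrt m$-Lipschitz function of $V$. Its mean is at most $Cm$ by Lemma 4.1, and (2.4) finishes the proof. ∎

### 4.3. The points which are not good form a sparse set

We use the multiscale decomposition of sparse random sets due to Gács, in the form explained in [DRS]. Put $r_j:=10^{(j+2)^2}$. Let $J$ be the least integer with $2^J\ge\log(25d^2)$. For $d$ large, $r_J\le\sqrt d$.

**Proposition 4.3.** *If $K$ is a large absolute constant and $N\ge K^2/\delta^2$, there is an open set of fields $V$, of probability at least $1-d^{-n}$, with the following property. There are finite sets $\Sigma_0,\dots,\Sigma_{J-1}\subset\mathbb P^n$ such that:*

1. *distinct points of $\Sigma_j$ are at distance greater than $r_{j+1}/10$;*
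2. *every point which is not good lies within distance $2r_j$ of $\Sigma_j$ for some $j$.*

*Proof.* Let $\mathcal N$ be a maximal $1$-separated subset of $\mathbb P^n$. It has at most $(25d)^n$ points. Put
$$\mathcal B_0:=\{p\in\mathcal N:\Theta(p)\ge K\}.$$
Since $K/\sqrt N\le\delta$, every point which is not good lies within distance $1$ of $\mathcal B_0$. Define $\mathcal B_{j+1}$ as the set of $p\in\mathcal B_j$ for which there is $p'\in\mathcal B_j$ with
$$r_j<\operatorname{dist}_d(p,p')\le r_{j+1}/10 .\tag{4.2}$$
The condition $\mathcal B_J=\varnothing$ is open in $V$. When it holds, take for $\Sigma_j$ a maximal subset of $\mathcal B_j\setminus\mathcal B_{j+1}$ with mutual distances greater than $r_j$. Then (1) and (2) hold.

It remains to bound the probability that $\mathcal B_J\ne\varnothing$. Define a *$0$-cluster* to be a point of $\mathcal N$, which is its own root. A *$(j+1)$-cluster* with root $p$ is a union of two $j$-clusters whose roots $p,p'$ satisfy (4.2). Each point of $\mathcal B_J$ is the root of a $J$-cluster contained in $\mathcal B_0$.

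A $j$-cluster lies within distance $r_j/4$ of its root. So the two halves of a $(j+1)$-cluster are at distance at least $r_j/2$ from each other. Hence a $J$-cluster has $2^J$ points. It satisfies the hypothesis of Lemma 4.2, since $\sum_j2^je^{-r_j^2/32}\le1$.

The number $a_j$ of $j$-clusters with a given root satisfies $a_{j+1}\le a_j^2\,r_{j+1}^{2n}$. As $\sum_j2^{-j}\log r_j<\infty$, we get $a_J\le e^{Cn2^J}$. For $K$ large, Lemma 4.2 now gives
$$\mathbf P(\mathcal B_J\ne\varnothing)\le(25d)^ne^{-n2^J}\le d^{-n}.\qquad∎$$

**Lemma 4.4.** *For $V$ as in Proposition 4.3, there are smooth functions $\chi$ and $\Psi$ on $\mathbb P^n$ such that $\chi$ satisfies the hypotheses of Proposition 3.3 and*
$$i\partial\bar\partial\Psi\ge\big(\tfrac12-\chi^2\big)\,\omega .$$

*Proof.* Put $R_j:=r_{j+1}/20$. The balls of radius $R_j$ about the points of $\Sigma_j$ are disjoint. For $a\in\Sigma_j$, put $q_a:=d\,\|z\|^2$, where $z$ is the standard affine chart centered at $a$. On the ball of radius $R_j$ about $a$,
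$$
\operatorname{dist}_d(a,\cdot)^2\le q_a\le2\operatorname{dist}_d(a,\cdot)^2,\qquad\omega_d\le i\partial\bar\partial q_a\le2\omega_d .
$$

Fix a smooth function $\chi_0:\mathbb R^+\to[0,1]$ equal to $0$ on $[0,9]$ and to $1$ on $[16,\infty)$. Put
$$\chi:=\prod_j\prod_{a\in\Sigma_j}\chi_0(q_a/r_j^2).$$
It vanishes at every point which is not good. Near a given point, at most one factor is nonconstant for each $j$. The differential and the complex Hessian of that factor are bounded by $C/r_j$ with respect to $\omega_d$. Since $\sum_j1/r_j<\infty$, (3.2) holds for $K$ large.

Next choose a smooth function $\mu_j\ge0$ with
$$\mu_j(q)=q\ \text{ on }[0,16r_j^2],\qquad\mu_j(q)=0\ \text{ for }q\ge R_j^2,\qquad\mu_j'\ge-32\,r_j^2/R_j^2 .$$
Put $\Psi_a:=-\int_{q_a}^\infty\mu_j(q)\,dq/q$. The eigenvalues of $i\partial\bar\partial\Psi_a$ with respect to $i\partial\bar\partial q_a$ are $\mu_j(q_a)/q_a$ and $\mu_j'(q_a)$. So $i\partial\bar\partial\Psi_a\ge\omega_d$ where $q_a\le16r_j^2$, and $i\partial\bar\partial\Psi_a\ge-64(r_j/R_j)^2\omega_d$ everywhere.

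For fixed $j$ the supports of the $\Psi_a$ are disjoint, and $\sum_j64(r_j/R_j)^2<\frac12$. Therefore $\Psi:=d^{-1}\sum_a\Psi_a$ satisfies $i\partial\bar\partial\Psi\ge\frac12\omega$ where $\chi<1$, and $i\partial\bar\partial\Psi\ge-\frac12\omega$ everywhere. ∎

## 5. Proof of the Main Theorem

The constants $\delta$, $K$ and $C_1$ are now fixed and absolute. Put $b:=\delta^2/(4C_1)$, and enlarge $n_0$ and $d_0$ so that both exceed $8/b$.

Let $\mathcal O$ be the set of foliations with nondegenerate singularities which are induced by a field as in Proposition 4.3. It is open and has volume at least $1-d^{-n}$. We prove a pointwise statement which applies to every normal $k$-plane.

**Proposition 5.1.** *Let $\mathscr F\in\mathcal O$ and $p\notin E$, and let $v_1,\dots,v_k$ be independent normal vectors at $p$. There is a smooth subharmonic function $u$ on $\mathbb D$ such that*
$$
\log\operatorname{vol}\big(\mathcal H_p(\zeta)v_1,\dots,\mathcal H_p(\zeta)v_k\big)\ge u(\zeta)+\frac{bn}2\log\frac{1+|\zeta|}{1-|\zeta|}.
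$$

*Proof.* By Proposition 3.3 and Lemma 4.4, the function
$$
u_0:=S+\frac f{C_1d}+2bNd\,\Psi-bNd\,\varphi
$$
satisfies
$$\Box u_0\ge bNd\,\big(2\chi^2+(1-2\chi^2)-1\big)\,\Box\varphi=0 .$$
The functions $f$, $\Psi$ and $s$ are bounded. So (2.2) gives
$$
2\log\operatorname{vol}=S-(k+d+1)\varphi-2\log s\ \ge\ u_0+a(d-1)\varphi-\text{const},
$$
where
$$a:=\frac{bNd-k-d-1}{d-1}\ge\frac{bn}2 .$$
The lower bound for $\eta$ in Lemma 2.1 gives
$$
(d-1)\varphi\ge-2\log|t'|+2\log\frac{1+|\zeta|}{1-|\zeta|}-\text{const}.
$$
Since $\log|t'|$ is harmonic, we can take $u:=\frac12u_0-a\log|t'|-\text{const}$. ∎

*End of the proof of Theorem 1.1.* Put $c:=b/2$ and take $v_1,\dots,v_k$ orthonormal. The volume in Proposition 5.1 is at most $\sigma_1\cdots\sigma_k=\|\bigwedge^k\mathcal H_p\|$. Assertion (1) follows from $m_r(u)\ge u(0)$.

By Itô's formula, $u(\zeta_\tau)$ is the sum of a continuous local martingale and a nondecreasing process. A continuous local martingale is a time-changed Brownian motion, so almost surely it does not tend to $-\infty$. Hence $\limsup u(\zeta_\tau)>-\infty$ almost surely. Since $\zeta_\tau$ escapes at speed $1$, assertion (2) follows. ∎

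## 6. Proof of the upper bound and concluding remarks

Here $d\ge2$, $n\ge2$, and the singularities are nondegenerate. Let $\Omega\subset\mathbb C^N$ be the cone over $\mathbb P^n\setminus E$.

Fix $x_0\in\Omega$, a unit vector $v\in\mathbb C^N$, and $h>0$ such that $x_0+zv\in\Omega$ for $|z|\le h$. Let $\mathcal U_z$ be the universal covering of the orbit of $V$ through $x_0+zv$, with its base point. Put
$$\mathcal U:=\bigsqcup_{|z|<h}\mathcal U_z .$$

By the Cartan–Hadamard theorem, the exponential maps of $g$ identify $\mathcal U$ with $h\mathbb D\times\mathbb C$. The functions $t$ and $x$ are smooth in this parametrization, and $(z,t):\mathcal U\to\mathbb C^2$ is a local diffeomorphism. This makes $\mathcal U$ a complex surface on which $x$ is holomorphic.

The next lemma is a case of a theorem of Ilyashenko [Il]. We include a direct proof, by a computation of the type used for geodesic length functions [AS].

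**Lemma 6.1.** *The surface $\mathcal U$ is Stein.*

*Proof.* Let $\rho$ be the $g$-distance to the base point in each fiber. The function $\rho^2$ is smooth. It suffices to show that it is plurisubharmonic, for then $\rho^2+|t|^2+(h^2-|z|^2)^{-1}$ is a strictly plurisubharmonic exhaustion. By continuity, it is enough to show that $\log\rho^2$ is subharmonic on each local holomorphic section of $\mathcal U\to h\mathbb D$ which avoids the base points.

Put $\psi:=(d-1)\varphi$. Let $\gamma(z,\tau)$, $\tau\in[0,1]$, be the $t$-coordinate of the geodesic joining the base point to the section. With primes denoting $\partial_\tau$, we have $\gamma''+\psi_t\gamma'^2=0$ and $\rho^2=e^\psi|\gamma'|^2$. Put
$$a:=\gamma_z/\gamma',\qquad b:=\gamma_{\bar z}/\gamma',\qquad\kappa:=\psi_{t\bar t}|\gamma'|^2>0,\qquad\mu:=\gamma'\psi_{t\bar z}.$$
The endpoints are holomorphic in $z$, so $b=0$ at $\tau=0,1$. Differentiating the geodesic equation gives
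$$a''=\kappa(a-\bar b)-\gamma'\psi_{tz},\qquad b''=\kappa(b-\bar a)-\mu .$$
We also have $\partial_z\log\rho^2=\psi_z+a'+\bar b'$ for every $\tau$, hence $\partial_z\log\rho^2=\int_0^1\psi_z\,d\tau+[a]_0^1$. Differentiating again and integrating by parts, we find
$$
\begin{aligned}
\partial_z\partial_{\bar z}\log\rho^2&=\int_0^1\big(\psi_{z\bar z}+\overline{a\mu}+\gamma'\psi_{tz}\,b\big)\,d\tau-[ab']_0^1\\
&=\int_0^1\Big(\psi_{z\bar z}-\frac{|\mu|^2}\kappa+\kappa|e|^2-\kappa|b|^2\Big)\,d\tau,
\end{aligned}
$$
where $e:=\bar a+\mu/\kappa$.

Now $\psi_{z\bar z}\ge|\mu|^2/\kappa$, because $\psi$ is plurisubharmonic. Multiplying $b''=\kappa(b-e)$ by $\bar b$ and integrating gives $\int\kappa|b|^2\le\int\kappa|e|^2$. So the last integral is nonnegative. ∎

We use the optimal $L^2$ extension theorem of Błocki and Guan–Zhou [Bl, GZ], in the following case of its version for Stein manifolds. *If $\Phi$ is a smooth plurisubharmonic function on $\mathcal U$, then every holomorphic function $u$ on $\mathcal U_0$ has a holomorphic extension $U$ to $\mathcal U$ with*
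$$
\frac1{\pi h^2}\int_{\mathcal U}|U|^2e^{-\Phi}\,dA(t)\,dA(z)\le\int_{\mathcal U_0}|u|^2e^{-\Phi}\,dA(t).\tag{6.1}
$$

Fix $\epsilon>0$. Define $I(x_0)$ as the infimum of $\int_{\mathcal U_0}|u|^2e^{-\epsilon\varphi}\,dA(t)$ over the holomorphic functions $u$ equal to $1$ at the base point. By Montel's theorem, $I$ is lower semicontinuous on $\Omega$. By the mean value inequality, it is locally bounded below by positive constants. It is locally bounded above too: test with $u=(t'/t'(0))^{-1-\epsilon/(d-1)}$ and use Lemma 2.1.

So $F:=-\log I$ is a locally bounded Borel function. Put
$$
D_hF(x_0,v):=\frac1{h^2}\Big(\frac1{\pi h^2}\int_{|z|<h}F(x_0+zv)\,dA(z)-F(x_0)\Big).
$$

**Lemma 6.2.** *We have $D_hF\ge0$. Suppose that $v$ has a nonzero normal class at $p=[x_0]$, and put $w(\zeta):=\|\mathcal H_p(\zeta)v\|^2$. Then*
$$
\int_0^1\exp\big(m_r(\log w-\epsilon\varphi)\big)\,r\,dr\le C\liminf_{h\to0}D_hF(x_0,v),
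$$
*where $C$ depends on $x_0$ and $\epsilon$ but not on $v$.*

*Proof.* Apply (6.1) with $\Phi=\epsilon\varphi$ to almost minimizing functions $u$. Let $U_0(z)$ be the value of $U$ at the base point of $\mathcal U_z$. Then the mean of $|U_0(z)|^2I(x_0+zv)$ over $\{|z|<h\}$ is at most $I(x_0)$, up to an arbitrarily small error. Since $\log|U_0|$ is subharmonic and $U_0(0)=1$, Jensen's inequality gives $D_hF\ge0$. This argument is that of [GZ]. We now perturb the weight to obtain the second assertion.

Fix $r_0<1$, and a smooth function $\xi:\mathbb D\to[0,1]$ with compact support, equal to $1$ on $r_0\mathbb D$. Using $t$, we identify a neighborhood of $\operatorname{supp}\xi\subset\mathcal U_0$ in $\mathcal U$ with a product having coordinates $(z,\zeta)$.

On $\mathcal U_0$, the derivative $\partial_zx$ is the solution of the variational equation issued from $v$. Therefore
$$\varphi_{z\bar z}-|\varphi_{z\bar t}|^2/\varphi_{t\bar t}=w>0 .$$
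It follows that $\Phi:=\epsilon\varphi-\frac\epsilon2|z|^2\xi w$ is strictly plurisubharmonic along $\operatorname{supp}\xi\subset\mathcal U_0$. Hence $\Phi$ is plurisubharmonic on $\mathcal U$ when $h$ is small. It equals $\epsilon\varphi$ on $\mathcal U_0$.

Let $u$ be holomorphic on $\mathcal U_z$, with $|z|$ small. We have $e^{-\Phi}\ge e^{-\epsilon\varphi}(1+\frac\epsilon2|z|^2\xi w)$. On $r_0\mathbb D$, the weight $e^{-\epsilon\varphi}$ is at least half of its value at $z=0$. Apply Jensen's inequality on each circle $|\zeta|=r<r_0$, and use the subharmonicity of $\log|ut'|$. We get
$$
\int_{\mathcal U_z}|u|^2e^{-\Phi}\,dA(t)\ge|u(0)|^2\big(I(x_0+zv)+\Gamma|z|^2\big),
$$
where
$$\Gamma:=\frac{\pi\epsilon}2\,|t'(0)|^2\int_0^{r_0}\exp\big(m_r(\log w-\epsilon\varphi)\big)\,r\,dr .$$

The argument of the first paragraph now shows that the mean of $\log\big(I(x_0+zv)+\Gamma|z|^2\big)$ over $\{|z|<h\}$ is at most $\log I(x_0)$. Since $I$ is bounded near $x_0$, this gives $\Gamma\le C\liminf D_hF(x_0,v)$, with $C$ independent of $r_0$ and $v$. Let $r_0\to1$. ∎

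*Proof of Theorem 1.2.* Let $\theta\ge0$ be a test function on $\Omega$. Then
$$\int\theta\,D_hF=\int F\,D_h\theta=O(1)\qquad\text{as }h\to0,$$
uniformly in the unit vector $v$. Since $D_hF\ge0$, Fatou's lemma shows that for almost every $x_0$ the function $v\mapsto\liminf D_hF(x_0,v)$ is integrable on the unit sphere.

The spherical mean of $\log\|\mathcal H_p(\zeta)v\|$ is at least $\log\|\mathcal H_p(\zeta)\|$ minus a constant independent of $\zeta$. So Lemma 6.2 and Jensen's inequality in $v$ give, for almost every $x_0$,
$$
\int_0^1\exp\big(2R\,\lambda_1(p,R)-\epsilon\,m_r(\varphi)\big)\,r\,dr<\infty .
$$
By Lemma 2.1, $m_r(\varphi)\le CR+O(1)$, with $C$ independent of $\epsilon$. Also, $dr/dR$ is comparable to $e^{-R}$. Therefore
$$
\int_1^\infty\exp\Big(\big(2\lambda_1(p,R)-1-C\epsilon\big)R\Big)\,dR<\infty .
$$
Letting $\epsilon$ run through a sequence tending to $0$ proves the first assertion.

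Suppose now that $\mathscr F$ is generic. By (2.2), the function
$$\log\|\mathcal H_p\|+\log s+(d+2)\log\|x\|$$
is the logarithm of the norm of a holomorphic family of linear maps. So its circular mean increases with $R$. By Proposition 2.2, this mean equals
$$\Big(\lambda_1(p,R)+\frac{d+2}{d-1}+o(1)\Big)R .$$
For large $R$, the first assertion provides $R'\in[R,R+1]$ with $\lambda_1(p,R')<\frac12+\epsilon$. Hence $\lambda_1(p,R)\le\frac12+\epsilon+o(1)$. ∎

*Proof of Corollary 1.3.* When Oseledec's theorem applies (see [N0]), the quantity $\tau^{-1}\log\|\bigwedge^k\mathcal H_p(\zeta_\tau)\|$ converges almost surely to the sum of the $k$ largest exponents. So assertion (1) follows from Theorem 1.1 (2), which holds on every leaf.

For assertion (2), let $j\le cn$. Theorems 1.1 and 1.2 give, for almost every $p$,
$$
cn-o(1)\le\lambda_1+\dots+\lambda_k\le\frac j2+\frac n2\max(\lambda_j,0)+o(1).
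$$
Hence $\liminf\lambda_j\ge c$. The upper bound is Theorem 1.2. ∎

We finish with the limits of these results and two questions.

**Remark 6.3.** The constants $n_0$ and $d_0$ furnished by the proof are very large. The method says nothing about the sign of the largest exponent on $\mathbb P^3$, or in small degree. What is the least $n$ for which an open set of foliations of $\mathbb P^n$ has a positive exponent?

**Remark 6.4.** We neither prove nor use the integrability of the holonomy cocycle. Theorem 1.1 does not require it, and it is only a sufficient condition for the hypothesis of Corollary 1.3 (1). Theorem 1.2 concerns Lebesgue almost every leaf, and gives no upper bound for an arbitrary harmonic current. We do not know whether the foliations in $\mathcal O$ are uniquely ergodic.

**Remark 6.5.** The value $1/2$ is the exponent of a classical homogeneous example. If $S$ is a compact quotient of the ball of $\mathbb C^2$, its complex geodesics lift to a foliation of the projectivized tangent bundle of $S$, and the Jacobi fields orthogonal to them grow like $e^{R/2}$. Does the largest exponent of a typical foliation of $\mathbb P^n$ tend to $1/2$ as $n$ and $d$ tend to infinity?
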